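\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{cite}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Hd}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Failure of the Nash--Kuiper theorem above the exponent $1/2$]{The Nash--Kuiper theorem fails above the exponent $1/2$ for every metric in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an obstruction to $C^{1,\theta}$ isometric approximation that applies to every Riemannian metric and every $\theta>1/2$. If a map from an $n$-dimensional manifold into $\R^{n+k}$ is a uniform limit of $C^{1,\theta}$ isometric immersions, then its metric error has rank at most $540k/(2\theta-1)$. No bound on the H\"older norms is assumed. Hence, for $\theta>1/2+270k/n$, no strictly short immersion can be approximated. This gives the upper bound $1/2$ in Gromov's conjecture on the critical exponent in the limit $n\to\infty$, in every codimension $k=o(n)$. For flat metrics we lower the threshold to $1/2+k/(2n-k)$ and extend the theorems of Chern--Kuiper, Tompkins and Hartman to H\"older classes. A H\"older version of Cartan's theorem on hyperbolic space follows.
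\end{abstract}

\maketitle

\section{Introduction and main results}

Let $(\mathcal{M}^{n},g)$ be a Riemannian manifold and let $e$ be the Euclidean metric of $\R^{n+k}$, $k\geq1$. A $C^{1}$ map $u:\mathcal{M}\to\R^{n+k}$ is an isometric immersion if $u^{\sharp}e=g$, that is,
\begin{align}\label{iso}
\partial_{i}u\cdot\partial_{j}u=g_{ij}
\end{align}
in local coordinates. For a general map $\bar u$ we call $g-\bar u^{\sharp}e$ the metric error, and we call $\bar u$ strictly short if this error is positive definite. Nash \cite{N1954} and Kuiper \cite{K1955} proved that every strictly short immersion is a uniform limit of $C^{1}$ solutions of \eqref{iso}. Smooth solutions in low codimension behave differently, because they obey the Gauss equation. For example, no compact flat manifold has a smooth isometric immersion with $k<n$ \cite{T1939,CK1952}.

The main open problem of the subject is to find the exponent $\theta_{c}$ at which approximation by $C^{1,\theta}$ solutions stops being possible. The value conjectured for hypersurfaces is $\theta_{c}=1/2$; see Gromov \cite{G2017} and the discussion in \cite{DP2020,I2026}.

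Lower bounds for $\theta_{c}$ come from convex integration. For $k=1$, Conti, De Lellis and Sz\'ekelyhidi \cite{CDS2012} reached $1/(1+n+n^{2})$, Cao, Hirsch and Inauen \cite{CHI2025} reached $1/(1+n^{2}-n)$, and Inauen \cite{I2026} reached $1/(2n-1)$. For $k=n\geq3$, Cao and Sz\'ekelyhidi \cite{CS2025} obtained $1/(n+2)$. In the local setting Zhao \cite{Z2025} raised this to $1/n$ for odd $n$ and to $1/(n+1)$ for even $n$. Lewicka and Li \cite{LL2026} treated all pairs $(n,k)$. In codimension $n(n-1)/2+1$ every $\theta<1$ is attainable on contractible domains, by \cite{CHIL2026} and the transfer principle of Inauen and Lewicka \cite{IL2026}.

Much less is known about upper bounds. Borisov \cite{B1958} proved that positively curved surfaces in $\R^{3}$ are convex if $\theta>2/3$ (see also \cite{CDS2012}), and De Lellis and Pakzad \cite{DP2020} proved that flat surfaces in $\R^{3}$ are developable in the same range. The evidence for the value $1/2$ comes from \cite{DI2020,CI2024}, where it is shown to be the threshold for an identity involving the Levi-Civita connection along a prescribed boundary. That identity does not by itself prevent the approximation of short maps. In higher codimension, Jerrard and Pakzad \cite{JP2017} proved developability of flat submanifolds under Sobolev assumptions on the second derivatives. We know of no obstruction in the literature to the Nash--Kuiper theorem for a smooth metric with $\theta<2/3$, or with $k\geq2$ and $\theta<1$.

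In this paper we give such an obstruction for every $\theta>1/2$ and every codimension, once the dimension is large. It needs no assumption on the curvature. Throughout, $C^{1,\theta}$ means locally $C^{1,\theta}$.

\begin{theorem}\label{Main01}
Let $\mathcal{M}^{n}$ be a smooth manifold with a continuous Riemannian metric $g$, and let $1/2<\theta\leq1$. Suppose that $\bar u:\mathcal{M}\to\R^{n+k}$ is a locally uniform limit of $C^{1,\theta}$ isometric immersions. Then
\begin{align}\label{rankbound}
\rank\,(g-\bar u^{\sharp}e)\leq\frac{540\,k}{2\theta-1}
\end{align}
at every point where $\bar u$ is differentiable.
\end{theorem}

The right-hand side of \eqref{rankbound} does not depend on $n$, while a strictly short map has an error of rank $n$. This gives the following.

\begin{corollary}\label{Cor01}
If
\[
\frac12+\frac{270\,k}{n}<\theta\leq1,
\]
then no strictly short immersion of any $n$-dimensional Riemannian manifold into $\R^{n+k}$ can be uniformly approximated by $C^{1,\theta}$ isometric immersions, even on a small open set.
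\end{corollary}

\begin{remark}
Thus $\limsup_{n\to\infty}\theta_{c}\leq1/2$ for hypersurfaces, and more generally whenever $k=o(n)$. For a fixed $\theta>1/2$, a Nash--Kuiper theorem requires a codimension proportional to the dimension, as in the setting of \cite{CS2025,Z2025}. The linear dependence on $k$ in \eqref{rankbound} is optimal: winding $k\leq n$ coordinates of $\R^{n}$ around small circles gives smooth isometric immersions whose limit has an error of rank $k$.
\end{remark}

\begin{remark}
We do not determine $\theta_{c}$. Theorem \ref{Main01} gives no information for $\theta\leq1/2$, for surfaces, or for $k=n$. The constant $540$ has not been optimized.
\end{remark}

For the flat metric, a second argument gives a much smaller constant and describes each individual immersion. Let $\Omega\subset\R^{n}$ be open and convex, and let $u:\Omega\to\R^{n+k}$ be a $C^{1}$ isometric immersion. The \emph{leaf} of $x\in\Omega$ is the set
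\[
L(x)=\{y\in\Omega:\ |u(y)-u(x)|=|y-x|\}.
\]
By Lemma \ref{leaves} below, the leaves are convex, they partition $\Omega$, and $\nabla u$ is constant on each of them. Denote
\begin{align}\label{ell}
\ell=\Big\lfloor\frac{2\theta+1}{4\theta-2}\,k\Big\rfloor .
\end{align}

\begin{theorem}\label{Main02}
Let $1/2<\theta\leq1$ and $n>\ell$. Let $u\in C^{1,\theta}(\Omega,\R^{n+k})$ be an isometric immersion of a convex open set $\Omega\subset\R^{n}$. Then for every $x\in\Omega$ and every affine subspace $E\ni x$ of dimension $\ell+1$, the set $L(x)\cap E$ is not compact. In particular, every leaf has dimension at least $n-\ell$.
\end{theorem}

This is a H\"older version of the Chern--Kuiper bound on the relative nullity \cite{CK1952}. It yields H\"older versions of the theorems of Tompkins \cite{T1939}, Hartman \cite{H1965} and Cartan \cite{C1919}.

\begin{corollary}\label{Cor02}
Let $1\leq k<n$ and $1/2<\theta\leq1$.
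\begin{itemize}
\item[(i)] If $\theta>\frac12+\frac{k}{2n-k}$, then no closed flat $n$-manifold has a $C^{1,\theta}$ isometric immersion into $\R^{n+k}$.
\item[(ii)] For every $C^{1,\theta}$ isometric immersion $u:\R^{n}\to\R^{n+k}$ there is a subspace $V$ of dimension at least $n-\ell-1$ such that $\partial_{\xi}u$ is constant for each $\xi\in V$.
\item[(iii)] If $\theta>\frac12+\frac{k+1}{2n-k-1}$, then no nonempty open subset of the hyperbolic space $\mathbb{H}^{n}$ has a $C^{1,\theta}$ isometric immersion into $\R^{n+k}$.
\end{itemize}
\end{corollary}

We outline the proof of Theorem \ref{Main01}. Two immersions of the same metric combine into an immersion $U$ of a flat domain into a pseudo-Euclidean space, so the curvature of $g$ plays no role. At scale $r$, a directional derivative $\partial_{\xi}U$ varies by $O(r^{2\theta})=o(r)$ in all but $2k$ directions. Moreover, for a generic $\xi$, few pairs of points have nearly equal values of $\partial_{\xi}U$ and gradients that differ in high rank. If one of the immersions, say $u$, contracted a disc of large dimension, then every map $x\mapsto x-A(x)u(x)-h(x)$ with $|A|\leq1$ and small $h$ would have a zero, by Brouwer's theorem. The two facts above allow us to choose $A$ so that the Jacobian of this map is small on average. The Lov\'asz local lemma then produces an $h$ for which there is no zero.

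Several ingredients have earlier counterparts. The estimate $O(r^{2\theta})$ is a form of the preservation of parallel transport for $\theta>1/2$ \cite{B1958,CDS2012,DI2020}. The generic direction $\xi$ plays the role of Moore's regular element of a flat bilinear form \cite{M1977}, and pairs of smooth immersions were studied through such forms by Dajczer and Florit \cite{DF2004}. The comparison of topological and metric size follows Gromov's work on H\"older maps into Carnot--Carath\'eodory spaces \cite{G1996} and on waists \cite{G2003}.

Section \ref{SEC02} contains the estimate for $\partial_{\xi}U$ and an interpolation lemma for matrices. In Section \ref{SEC03} we prove Theorem \ref{Main01} through a comparison principle, Proposition \ref{pro01}. Section \ref{SEC04} treats the flat case.

\section{Preliminaries}\label{SEC02}

\subsection{Notations and auxiliary estimates}
We fix $\theta\in(1/2,1]$. Constants $C$ may depend on the dimensions, on $\theta$, and on the given maps and compact sets, but not on the small parameters $\eps$ and $r$. For a function $\psi$ on $\R^{n}$ we write $\psi_{r}=r^{-n}\psi(\cdot/r)$, and $\varphi$ is a standard mollifier supported in the unit ball.

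For a matrix $A$, $|A|$ is the operator norm and $s_{1}(A)\geq s_{2}(A)\geq\cdots$ are the singular values, continued by zeros. Thus $s_{i+1}(A)\leq t$ if and only if $|A\zeta|\leq t|\zeta|$ on some subspace of codimension at most $i$. We have $s_{i}(A^{t})=s_{i}(A)$, $s_{i}(AA')\leq s_{i}(A)|A'|$ and
\begin{align}\label{weyl}
s_{i+j+1}(A+A')\leq s_{i+1}(A)+s_{j+1}(A').
\end{align}
If $A$ has $m$ columns and $s_{c}(A)\geq t>0$, then the singular value decomposition gives, for every vector $b$,
\begin{align}\label{slab}
\big|\{\xi\in\R^{m}:\ |\xi|\leq1,\ |A\xi-b|\leq\delta\}\big|\leq C(m)(\delta/t)^{c}.
\end{align}

Let $J$ be a diagonal matrix of size $n+\kappa$ with diagonal entries $\pm1$. For $Q\in\R^{(n+\kappa)\times n}$ write $Q^{\ast}=Q^{t}J$.

\begin{lemma}\label{lemtan}
Let $\Omega\subset\R^{n}$ be open, let $U\in C^{1,\theta}(\Omega,\R^{n+\kappa})$, and suppose that $Q=\nabla U$ satisfies $Q^{\ast}Q=\Id$. Then, for $x,y$ in a compact subset of $\Omega$,
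\begin{align}\label{tan}
|Q(x)^{\ast}(Q(y)-Q(x))|\leq C|x-y|^{2\theta}.
\end{align}
On the same set, for $|\xi|\leq1$ and small $r$, the map $\pi_{r}=(\partial_{\xi}U)\ast\varphi_{r}$ satisfies
\begin{align}\label{moll}
|\pi_{r}-\partial_{\xi}U|\leq Cr^{\theta},\qquad s_{1}(\nabla\pi_{r})\leq Cr^{\theta-1},\qquad s_{\kappa+1}(\nabla\pi_{r})\leq Cr^{2\theta-1}.
\end{align}
\end{lemma}

\begin{proof}
In \eqref{tan} we may assume that $r=|x-y|$ is small. Fix $x$ and put $w(z)=Q(x)^{\ast}U(z)-z$. Then $\nabla w=Q(x)^{\ast}(Q-Q(x))$, and the symmetric part of $\nabla w$ is
\[
H=-\tfrac12(Q-Q(x))^{\ast}(Q-Q(x)).
\]
The $\theta$-H\"older seminorm of $H$ on $B_{3r}(x)$ is at most $Cr^{\theta}$. As in the proof of Korn's inequality, we use the distributional identity
\[
\partial_{j}\partial_{l}w_{i}=\partial_{j}H_{il}+\partial_{l}H_{ij}-\partial_{i}H_{jl}.
\]
For $\psi\in C_{c}^{\infty}(B_{1})$ and $0<s\leq r$ it gives $|\nabla^{2}w\ast\psi_{s}|\leq C(\psi)r^{\theta}s^{\theta-1}$ on $B_{2r}(x)$. Since $\partial_{s}\varphi_{s}=-\sum_{j}\partial_{j}(\psi^{j}_{s})$ with $\psi^{j}(z)=z_{j}\varphi(z)$, we obtain on $B_{2r}(x)$
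\[
|\nabla w-\nabla w\ast\varphi_{r}|\leq Cr^{\theta}\int_{0}^{r}s^{\theta-1}\,ds\leq Cr^{2\theta},\qquad |\nabla^{2}w\ast\varphi_{r}|\leq Cr^{2\theta-1}.
\]
Hence $|\nabla w(y)|=|\nabla w(y)-\nabla w(x)|\leq Cr^{2\theta}$, which is \eqref{tan}.

The first bound in \eqref{moll} is standard, and the second follows from
\[
\partial_{j}\pi_{r}(x)=\int(Q(y)-Q(x))\xi\;\partial_{j}\varphi_{r}(x-y)\,dy.
\]
This formula and \eqref{tan} also give $|QQ^{\ast}\nabla\pi_{r}|\leq Cr^{2\theta-1}$. The matrix $\Id-QQ^{\ast}$ is a projection of rank $\kappa$, so the third bound follows.
\end{proof}

\subsection{Interpolation of matrices}
Suppose that each of $N$ matrices differs from a matrix $Q$ by a matrix of rank $c$. A convex combination of them may differ from $Q$ in rank $Nc$. The next lemma provides a nonlinear average for which the rank, up to a small error, stays bounded independently of $N$.

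\begin{lemma}\label{lemint}
Let $c,m,d$ be positive integers, let $M\geq1$, and let $\eps>0$ be small in terms of these numbers. For any finite family $Q_{a}\in\R^{d\times m}$ with $|Q_{a}|\leq M$ there is a map $\lambda\mapsto\bar Q(\lambda)\in\R^{d\times m}$, defined for weights $\lambda_{a}\geq0$ with $\sum\lambda_{a}=1$, such that:
\begin{itemize}
\item[(i)] $|\bar Q(\lambda)-\bar Q(\lambda')|\leq\eps^{-3}\sum_{a}|\lambda_{a}-\lambda_{a}'|$;
\item[(ii)] if $|Q|\leq M$ and $s_{c+1}(Q_{a}-Q)\leq\eps^{2}$ for all $a$ with $\lambda_{a}>0$, then
\[
s_{32c+1}(\bar Q(\lambda)-Q)\leq\eps.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $\mathcal{P}$ be the space of positive definite forms on $\R^{m}\times\R^{d}$, with the Riemannian metric $\operatorname{tr}(G^{-1}\dot GG^{-1}\dot G)$. It is a Cartan--Hadamard manifold, linear changes of variables act on it isometrically, and
\[
\dist(G,\Id)^{2}=\sum_{i}(\log\mu_{i})^{2},
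\]
where the $\mu_{i}$ are the eigenvalues of $G$ \cite[Chapter 6]{B2007}. Balls are geodesically convex. So are the sets $\{\Lambda^{-1}\Id\leq G\leq\Lambda\Id\}$, because a weighted geometric mean lies between the harmonic and arithmetic means. The barycenter of a probability measure on $\mathcal{P}$ lies in every closed convex set containing its support, and it is a $1$-Lipschitz function of the measure in the Wasserstein distance $W_{1}$ \cite[Section 6]{S2003}.

We write $G[w]=G(w,w)$. For $X\in\R^{d\times m}$ put $N_{X}(y,z)=(y,z-Xy)$ and $G_{X}=N_{X}^{t}N_{X}$. In suitable orthonormal bases, $N_{X}$ consists of an identity block and of $2\times2$ blocks of determinant $1$ and norm at most $1+s_{i}(X)$. Since $N_{X}N_{Y}=N_{X+Y}$,
\begin{align}\label{distXY}
\dist(G_{X},G_{Y})^{2}\leq8\sum_{i=1}^{m}\log^{2}\big(1+s_{i}(X-Y)\big).
\end{align}
Conversely, for $G\in\mathcal{P}$ let $X(G)y$ be the minimizer of $z\mapsto G[(y,z)]$. Then $X(N_{Y}^{t}GN_{Y})=X(G)+Y$, and
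\begin{align}\label{minim}
G\big((y,X(G)y),(0,z)\big)=0,\qquad G[(y,X(G)y)]\leq G[(y,0)]
\end{align}
for all $y,z$. Let $\bar G(\lambda)$ be the barycenter of the points $G_{Q_{a}/\eps^{2}}$ with weights $\lambda_{a}$, and define
\[
\bar Q(\lambda)=\eps^{2}X(\bar G(\lambda)).
\]

To prove (i), put $\Lambda=(1+M\eps^{-2})^{2}$. The points $G_{Q_{a}/\eps^{2}}$, and hence all $\bar G(\lambda)$, lie in the convex set $\{\Lambda^{-1}\Id\leq G\leq\Lambda\Id\}$, whose diameter is at most $C\log\Lambda$. So
\[
\dist(\bar G(\lambda),\bar G(\lambda'))\leq C\log\Lambda\sum_{a}|\lambda_{a}-\lambda_{a}'|.
\]
Along a unit speed curve in this set, $|\dot G(w,w')|^{2}\leq G[w]G[w']$. Differentiate the identity in \eqref{minim} and take $z=\dot Xy$. This gives $G[(0,\dot Xy)]\leq G[(y,Xy)]\leq G[(y,0)]$, so $|\dot X|\leq\Lambda$. Therefore $\bar Q$ has Lipschitz constant at most $C\eps^{2}\Lambda\log\Lambda\leq\eps^{-3}$.

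To prove (ii), put $Y=Q/\eps^{2}$ and $G=N_{-Y}^{t}\bar G(\lambda)N_{-Y}$, so that $\eps^{2}X(G)=\bar Q(\lambda)-Q$. By \eqref{distXY} and the convexity of balls centered at $G_{Y}$,
\[
\dist(G,\Id)^{2}=\dist(\bar G(\lambda),G_{Y})^{2}\leq8c\log^{2}(1+2M\eps^{-2})+8m<(32c+1)\log^{2}\eps.
\]
Hence at most $32c$ eigenvalues of $G$ lie outside $[\eps,\eps^{-1}]$. Require $(y,0)$ to be orthogonal to the eigenvectors with eigenvalue above $\eps^{-1}$, and $(y,X(G)y)$ to be orthogonal to those with eigenvalue below $\eps$. These are at most $32c$ linear conditions on $y$. For such $y$, \eqref{minim} gives $\eps|X(G)y|^{2}\leq\eps^{-1}|y|^{2}$. Thus $s_{32c+1}(X(G))\leq\eps^{-1}$, which is (ii).
\end{proof}

We finally recall the symmetric form of the Lov\'asz local lemma \cite[Chapter 5]{AS2016}.

\begin{lemma}\label{LLL}
Consider finitely many events, each of which is mutually independent of all but at most $N\geq1$ of the others. If each has probability at most $1/(3N+3)$, then with positive probability none of them occurs.
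\end{lemma}

\section{The proof of Theorem \ref{Main01}}\label{SEC03}

Introduce the constants
\begin{align}\label{pc}
p=\frac{2k\theta}{2\theta-1}\geq2k,\qquad c=\lfloor4p\rfloor,\qquad d=n+2k.
\end{align}
The following proposition compares an immersion $u$ with a graph $x\mapsto(x,v(x))$ that induces the same metric.

\begin{prop}\label{pro01}
Let $\Omega\subset\R^{n}$ be open, and let $u\in C^{1,\theta}(\Omega,\R^{n+k})$ and $v\in C^{1,\theta}(\Omega,\R^{k})$ satisfy
\begin{align}\label{pair}
\nabla u^{t}\nabla u=\Id+\nabla v^{t}\nabla v.
\end{align}
Let $E\subset\R^{n}$ be a subspace of dimension $m>269p$, and suppose that the disc $B=\{x\in E:|x|\leq R\}$ lies in $\Omega$. Then
\[
\max_{x\in E,\,|x|=R}|u(x)-z|\geq R\qquad\text{for every }z\in\R^{n+k}.
\]
\end{prop}

\begin{remark}
The conclusion does not involve the H\"older norms of $u$ and $v$. This is why Theorem \ref{Main01} needs no uniform bound on the approximating sequence.
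\end{remark}

We argue by contradiction. After subtracting $z$ from $u$, we assume that for some $\tau>0$,
\begin{align}\label{small}
|u(x)|<R-\tau\qquad\text{for }x\in E,\ |x|=R.
\end{align}
We identify $E$ with $\R^{m}$, write $D$ for the differential along $E$, and use the Lebesgue measure of $E$. Constants may also depend on $\tau$. By \eqref{pair},
\begin{align}\label{pairE}
Du^{t}Du=\Id+Dv^{t}Dv,\qquad s_{k+1}(Du)\leq1.
\end{align}

\subsection{Mollification and choice of a direction}
The map $U=(u,v):\Omega\to\R^{d}$ satisfies the assumptions of Lemma \ref{lemtan} with $\kappa=2k$ and $J=\mathrm{diag}(\Id_{n+k},-\Id_{k})$. For small $\eps>0$, define $r$ by $r^{2\theta-1}=\eps^{12}$. Then
\begin{align}\label{scales}
r^{\theta}\leq\eps^{12},\qquad r^{-2k\theta}=\eps^{-12p}.
\end{align}

For $\xi\in E$ with $|\xi|\leq1$, let $\mathcal{Z}(\xi)$ be the set of pairs $(x,x')\in B\times B$ such that
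\[
s_{c+1}(Du(x)-Du(x'))>\eps^{2}\quad\text{and}\quad|(Du(x)-Du(x'))\xi|\leq3\sqrt d\,\eps^{8}.
\]
By \eqref{slab}, a given pair belongs to $\mathcal{Z}(\xi)$ only for a set of $\xi$ of measure at most $C\eps^{6(c+1)}$. By Fubini's theorem we can fix $\xi$ so that
\begin{align}\label{badpairs}
|\mathcal{Z}(\xi)|\leq C\eps^{6(c+1)}.
\end{align}
Put $\pi_{r}=(\partial_{\xi}U)\ast\varphi_{r}$. On $B$, \eqref{moll} gives
\begin{align}\label{pir}
|\pi_{r}-\partial_{\xi}U|\leq C\eps^{12},\qquad s_{1}(D\pi_{r})\leq C\eps^{12}r^{-\theta},\qquad s_{2k+1}(D\pi_{r})\leq C\eps^{12}.
\end{align}

\subsection{Construction of the matrix field}
Fix a nonnegative $\psi\in C_{c}^{\infty}((-1,1)^{d})$ whose integer translates sum to $1$. For $a\in\mathbb{Z}^{d}$ define
\[
\chi_{a}(x)=\psi(\eps^{-8}\pi_{r}(x)-a),\qquad B_{a}=\{x\in B:\chi_{a}(x)>0\}.
\]
We keep only the finitely many $a$ for which $B_{a}\neq\emptyset$. Each $B_{a}$ is relatively open in $B$, so it has positive measure. A point lies in at most $2^{d}$ of these sets, and $B_{a}\cap B_{b}\neq\emptyset$ implies $|a-b|_{\infty}\leq1$.

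If $x,x'\in B_{a}$, then $|\partial_{\xi}U(x)-\partial_{\xi}U(x')|\leq3\sqrt d\,\eps^{8}$ by \eqref{pir}. So, by Fubini's theorem, there is $x_{a}\in B_{a}$ for which the set
\[
Z_{a}=\{x\in B_{a}:\ s_{c+1}(Du(x)-Du(x_{a}))>\eps^{2}\}
\]
satisfies $|Z_{a}||B_{a}|\leq|\mathcal{Z}(\xi)|$. Since $Z_{a}\subset B_{a}$, \eqref{badpairs} gives
\begin{align}\label{Za}
|Z_{a}|\leq C\eps^{3(c+1)}.
\end{align}

Apply Lemma \ref{lemint} to the matrices $Q_{a}=Du(x_{a})$ with $M=\max_{B}|Du|$. Let $\bar Q(x)$ be their average with the weights $\lambda_{a}=\chi_{a}(x)$. Replace each singular value $s$ of $\bar Q(x)$ by $\min\{s,1\}$, and call the resulting matrix $A(x)^{t}$. This operation is the nearest point projection onto the convex set $\{|X|\leq1\}$ in the Hilbert--Schmidt norm, so it is Lipschitz. Hence
\begin{align}\label{ALip}
|A|\leq1,\qquad|A(x)-A(x')|\leq C\eps^{-11}|\pi_{r}(x)-\pi_{r}(x')|.
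\end{align}

\begin{lemma}\label{lemgood}
If $x\in B\setminus\bigcup_{b}Z_{b}$, then $s_{64c+2k+1}(\Id-A(x)Du(x))\leq C\eps$.
\end{lemma}

\begin{proof}
Lemma \ref{lemint}(ii) with $Q=Du(x)$ gives $s_{32c+1}(\bar Q-Du)\leq\eps$ at $x$. By \eqref{pairE} and \eqref{weyl}, $s_{32c+k+1}(\bar Q)\leq1+\eps$, and therefore $s_{32c+k+1}(\bar Q-A^{t})\leq\eps$. Now apply \eqref{weyl} to
\[
\Id-A\,Du=-Dv^{t}Dv+(Du-\bar Q)^{t}Du+(\bar Q-A^{t})^{t}Du,
\]
where the first term has rank at most $k$.
\end{proof}

\subsection{Random perturbations}
Let the vectors $h_{a}$ be independent and uniformly distributed in $\{h\in E:|h|\leq\tau\}$. Define $\Phi:B\to E$ by
\begin{align}\label{Phi}
\Phi(x)=x-A(x)u(x)-\sum_{a}\chi_{a}(x)h_{a}.
\end{align}
The compact sets $B_{a}'=\{x\in B:\chi_{a}(x)\geq2^{-d}\}$ cover $B$. Let $\mathcal{E}_{a}$ be the event that $\Phi$ has a zero in $B_{a}'$.

\begin{lemma}\label{lemprob}
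For every $a$,
\[
\mathbb{P}(\mathcal{E}_{a})\leq C\eps^{3(c+1)-12p}+C\eps^{m-64c-2k-12p},
\]
where $C$ is independent of $a$ and $\eps$.
\end{lemma}

\begin{proof}
Fix all $h_{b}$ with $b\neq a$. On $B_{a}$ define the locally Lipschitz map
\[
\Psi(x)=\frac{1}{\chi_{a}(x)}\Big(x-A(x)u(x)-\sum_{b\neq a}\chi_{b}(x)h_{b}\Big).
\]
Then $\Phi(x)=0$ if and only if $\Psi(x)=h_{a}$. Put $S=\{x\in B_{a}':|\Psi(x)|\leq\tau\}$. By the area formula, the conditional probability of $\mathcal{E}_{a}$ is at most
\begin{align}\label{area}
C|\Psi(S)|\leq C\int_{S}|\det D\Psi|\,dx.
\end{align}
Almost everywhere on $S$ we have $\chi_{a}D\Psi=(\Id-A\,Du)-W$, where
\[
W\zeta=(\partial_{\zeta}A)u+\sum_{b\neq a}(\partial_{\zeta}\chi_{b})h_{b}+(\partial_{\zeta}\chi_{a})\Psi,\qquad\zeta\in E.
\]
By \eqref{ALip} and the definition of the $\chi_{b}$, $|W\zeta|\leq C\eps^{-11}|D\pi_{r}\,\zeta|$ for all $\zeta$. So \eqref{pir} gives
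\[
s_{1}(W)\leq C\eps r^{-\theta},\qquad s_{2k+1}(W)\leq C\eps.
\]
The matrix $\Id-A\,Du$ is bounded, $\chi_{a}\geq2^{-d}$ on $S$, and $\eps r^{-\theta}\geq1$. Hence the first $2k$ singular values of $D\Psi$ are at most $C\eps r^{-\theta}$, and the others are at most $C$. By \eqref{scales},
\begin{align}\label{detall}
|\det D\Psi|\leq C\eps^{2k-12p}\qquad\text{a.e. on }S.
\end{align}
Outside $\bigcup_{b}Z_{b}$, Lemma \ref{lemgood} and \eqref{weyl} show in addition that the last $m-64c-4k$ singular values are at most $C\eps$. Thus
\begin{align}\label{detgood}
|\det D\Psi|\leq C\eps^{m-64c-2k-12p}\qquad\text{a.e. on }S\setminus\bigcup_{b}Z_{b}.
\end{align}
At most $3^{d}$ of the sets $Z_{b}$ meet $S$. Inserting \eqref{Za}, \eqref{detall} and \eqref{detgood} into \eqref{area} proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro01}]
By \eqref{pc},
\[
3(c+1)>12p,\qquad64c+2k+12p\leq269p<m.
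\]
So Lemma \ref{lemprob} gives $\max_{a}\mathbb{P}(\mathcal{E}_{a})\to0$ as $\eps\to0$. The event $\mathcal{E}_{a}$ depends only on the $h_{b}$ with $|a-b|_{\infty}\leq1$. It is therefore mutually independent of all but at most $5^{d}$ other events, and this number does not depend on $\eps$. For small $\eps$, Lemma \ref{LLL} provides a choice of the $h_{a}$ for which $\Phi$ has no zero in $B$.

On the other hand, \eqref{small} and $|A|\leq1$ give $|\Phi(x)-x|<R$, and hence $x\cdot\Phi(x)>0$, whenever $|x|=R$. By Brouwer's theorem $\Phi$ has a zero in $B$. This is a contradiction.
\end{proof}

\subsection{The proof of Theorem \ref{Main01}}
Let $u_{j}$, $j\geq1$, be $C^{1,\theta}$ isometric immersions converging locally uniformly to $\bar u$, and let $\bar u$ be differentiable at $x_{0}$. Projecting $u_{1}$ orthogonally onto its tangent plane at $x_{0}$ gives a $C^{1,\theta}$ chart centered at $x_{0}$. In this chart, up to a rigid motion, $u_{1}(x)=(x,v(x))$ with $v\in C^{1,\theta}$ and $\nabla v(0)=0$. So $g=\Id+\nabla v^{t}\nabla v$, $g(0)=\Id$, and each pair $(u_{j},v)$ satisfies \eqref{pair}.

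The map $\bar u$ does not increase distances, so $\Id-\nabla\bar u(0)^{t}\nabla\bar u(0)\geq0$. Suppose that this matrix has rank $m>540k/(2\theta-1)$. Then $m>269p$. The matrix is positive definite on its range $E$, so there is $\beta<1$ with $|\nabla\bar u(0)x|\leq\beta|x|$ for $x\in E$. For small $R$ it follows that
\[
\max_{x\in E,\,|x|=R}|\bar u(x)-\bar u(0)|<R.
\]
For large $j$ the same inequality holds for $|u_{j}(x)-\bar u(0)|$. This contradicts Proposition \ref{pro01}. \qed

\section{Further analysis for the flat case}\label{SEC04}

In this section $\Omega\subset\R^{n}$ is open and convex, $u:\Omega\to\R^{n+k}$ is a $C^{1}$ map, and $Q=\nabla u$ satisfies $Q^{t}Q=\Id$. In particular $u$ is $1$-Lipschitz. Let
\[
T_{x}(y)=u(x)+Q(x)(y-x)
\]
be the tangent affine map at $x$. We deduce Theorem \ref{Main02} from a bound on the topological dimension of the set of these maps.

\subsection{Leaves}

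\begin{lemma}\label{leaves}
We have $y\in L(x)$ if and only if $T_{y}=T_{x}$. Each leaf is convex and closed in $\Omega$.
\end{lemma}

\begin{proof}
If $T_{y}=T_{x}$, then $u(y)=T_{x}(y)$ and $y\in L(x)$. Conversely, let $y\in L(x)\setminus\{x\}$. It suffices to show that $Q$ is constant on $[x,y]$. Assume that $x=0$, $u(0)=0$ and $y=le_{1}$. Since $u$ is $1$-Lipschitz, $u(te_{1})=t\omega$ on $[0,l]$ for a unit vector $\omega$. For a unit vector $\zeta\perp e_{1}$ put
\[
f(t,s)=u(te_{1}+s\zeta),\qquad\phi=f\cdot\omega-t,\qquad\gamma=\partial_{t}f-\omega,\qquad b(t)=\partial_{s}f(t,0).
\]
The vectors $\partial_{t}f$ and $\partial_{s}f$ are orthonormal, so
\[
\partial_{t}\phi=-\tfrac12|\gamma|^{2},\qquad\partial_{s}\phi=-\gamma\cdot\partial_{s}f.
\]
Let $I\subset(0,l)$ be a compact interval. The Lipschitz bounds at $x$ and $y$ give
\[
l-\sqrt{(l-t)^{2}+s^{2}}\leq f\cdot\omega\leq\sqrt{t^{2}+s^{2}}.
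\]
Hence $|\phi|\leq Cs^{2}$ for $t\in I$, and so $\int_{I}|\gamma|^{2}dt\leq Cs^{2}$. As $s\to0$, the functions $\gamma/s=\partial_{t}[(f(t,s)-f(t,0))/s]$ tend to $b'$ in distributions, and therefore weakly in $L^{2}(I)$. Since $|b|=1$, we have $b\cdot b'=0$.

Let $\chi\geq0$ be smooth and supported in $I$, and put $F(s)=\int\chi|\gamma|^{2}dt=2\int\chi'\phi\,dt$. Then $F(0)=0$ and
\[
\frac{F'(s)}{s}=-2\int\chi'\,\frac{\gamma}{s}\cdot\partial_{s}f\,dt\longrightarrow-2\int\chi'\,b'\cdot b\,dt=0.
\]
Thus $F(s)=o(s^{2})$, and weak lower semicontinuity gives $\int\chi|b'|^{2}dt=0$. So $b$ is constant.
\end{proof}

\subsection{Two lemmas from dimension theory}
We write $\dim$ for the covering dimension, with $\dim\emptyset=-1$, and $\Hd^{t}$, $\Hd^{t}_{\infty}$ for Hausdorff measure and content. We use the following facts about separable metric spaces \cite[Chapters III, VI, VII]{HW1941}.
\begin{itemize}
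\item[(D1)] A countable union of closed sets of dimension at most $q$ has dimension at most $q$.
\item[(D2)] If $\dim X\geq q$, then $\Hd^{q}(X)>0$.
\item[(D3)] We have $\dim X\leq q$ if and only if every continuous map from a closed subset of $X$ to $\mathbb{S}^{q}$ extends to $X$. If $X$ is also compact, then every continuous map $X\to\R^{q+1}$ is a uniform limit of continuous maps that omit $0$.
\item[(D4)] Let $f_{i}:X_{i}\to\mathbb{S}^{q}$, $i=1,2$, be continuous maps on closed sets. If the subset of $X_{1}\cap X_{2}$ where they differ has dimension at most $q-1$, then $f_{1}$ extends to $X_{1}\cup X_{2}$.
\end{itemize}
The first lemma is a variant of the theorems of Hurewicz and Va\u{\i}n\v{s}te\u{\i}n on maps that lower dimension; see \cite{E1978}.

\begin{lemma}\label{lemHur}
Let $X$ be a compact metric space, let $\pi:X\to\R^{N}$ be continuous, and put $D_{q}=\{z:\dim\pi^{-1}(z)\geq q\}$. If $\Hd^{m-q}(D_{q})=0$ for $q=0,\dots,m$, then $\dim X\leq m-1$.
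\end{lemma}

\begin{proof}
We use induction on $m$. If $m=0$, then $X$ is empty. Let $m\geq1$. By Eilenberg's inequality, almost every coordinate hyperplane $P=\{z_{i}=t\}$ satisfies $\Hd^{m-1-q}(D_{q}\cap P)=0$ for all $q\leq m-1$. For these hyperplanes, $\dim\pi^{-1}(P)\leq m-2$ by induction.

Let $f:F\to\mathbb{S}^{m-1}$ be continuous on a closed set $F\subset X$. Since $D_{m}=\emptyset$, (D3) shows that $f$ extends over $F\cup\pi^{-1}(z)$ for each $z$, and hence over a neighborhood of this set. By compactness, we can cover $\pi(X)$ by the closed boxes $R_{1},\dots,R_{l}$ of a grid formed by hyperplanes as above, such that $f$ extends over each $F\cup\pi^{-1}(R_{i})$. By (D1), the preimage of $R_{i}\cap\bigcup_{j<i}R_{j}$ has dimension at most $m-2$. Applying (D4) successively, we extend $f$ to $X$. Now (D3) gives the claim.
\end{proof}

The proof of the second lemma uses Cellina's approximate selections \cite{C1969}.

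\begin{lemma}\label{lemconv}
Let $X\subset\R^{N}$ be compact, and let $f$ be a continuous map from $X$ onto a metric space $Y$, with convex fibers. Then $\dim Y\leq\dim X$.
\end{lemma}

\begin{proof}
Given $\eps>0$, choose $\delta$ so that $|x-x'|\leq3\delta$ implies $\dist(f(x),f(x'))<\eps$. Cover $X$ by finitely many open subsets $O_{j}$ of $\R^{N}$ of diameter less than $\delta$, with multiplicity at most $\dim X+1$. They cover the $\eta$-neighborhood of $X$ for some $\eta\in(0,\delta)$.

Cover $Y$ by finitely many balls $B(y_{i},\rho_{i})$, $\rho_{i}<\eps$, such that $f^{-1}(B(y_{i},2\rho_{i}))$ lies in the $\eta$-neighborhood of $f^{-1}(y_{i})$. Take a subordinate partition of unity $\phi_{i}$ and points $x_{i}\in f^{-1}(y_{i})$, and put $\sigma=\sum\phi_{i}x_{i}$. Given $y$, choose the index $i$ with the largest $\rho_{i}$ among those with $\phi_{i}(y)>0$. By convexity, $\sigma(y)$ lies within distance $\eta$ of $f^{-1}(y_{i})$, and $\dist(y,y_{i})<\eps$. Hence the open sets $\sigma^{-1}(O_{j})$ cover $Y$, have diameter at most $3\eps$, and have multiplicity at most $\dim X+1$.
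\end{proof}

\subsection{The dimension of the space of leaves}

\begin{prop}\label{pro02}
Assume that $u\in C^{1,\theta}$. Let $E\subset\R^{n}$ be a subspace of dimension $m>\frac{2\theta+1}{4\theta-2}k$, and let $B\subset E\cap\Omega$ be compact and convex. Then $\mathcal{K}=\{T_{x}:x\in B\}$ has dimension at most $m-1$.
\end{prop}

\begin{proof}
Write $T:B\to\mathcal{K}$ for the map $x\mapsto T_{x}$. Its fibers are convex by Lemma \ref{leaves}. By Lemma \ref{lemconv} and (D2), every closed set $F\subset\mathcal{K}$ satisfies
\begin{align}\label{thick}
\dim F\geq q\quad\Longrightarrow\quad\Hd^{q}(T^{-1}(F))>0.
\end{align}
For $\xi\in E$ with $|\xi|\leq1$, define $\pi:\mathcal{K}\to\R^{n+k}$ by $\pi(T_{x})=Q(x)\xi$, and put
\[
B_{z}=\{x\in B:Q(x)\xi=z\}.
\]
We verify the assumption of Lemma \ref{lemHur} for almost every $\xi$.

Let $r=2^{-i}$ and $\rho=r^{2\theta}$. For each dyadic cube $I\subset E$ of side $r$ that meets $B$, pick $x_{I}\in I\cap B$ and put $Q_{I}=Q(x_{I})$. Let $\mathcal{N}_{I}$ be a $\rho$-net, with at most $Cr^{-k\theta}$ points, in a ball of radius $Cr^{\theta}$ of the $k$-dimensional space $(\operatorname{im}Q_{I})^{\perp}$. By \eqref{tan} with $J=\Id$, we can choose these nets independently of $\xi$ so that every $x\in I\cap B$ satisfies
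\begin{align}\label{net}
|Q_{I}^{t}Q(x)\xi-\xi|\leq C_{1}\rho,\qquad|Q(x)\xi-Q_{I}\xi-\nu|\leq C_{1}\rho\quad\text{for some }\nu\in\mathcal{N}_{I}.
\end{align}
In Steps 1 and 2, $\eta$ ranges over the reciprocals of positive integers, and constants may depend on $\eta$.

{\bf Step 1.} For $t\geq0$ put $Y_{t}=\{z:\Hd^{t}(B_{z})>0\}$. We claim that, for integers $j\geq0$,
\begin{align}\label{step1}
m-t+k\theta<2\theta j\quad\Longrightarrow\quad\Hd^{j}(Y_{t})=0.
\end{align}
It suffices to treat the set of $z$ with $\Hd^{t}_{\infty}(B_{z})\geq\eta$. For such $z$, the set $B_{z}$ meets at least $r^{-t}/C$ cubes. So there are at least $r^{-t}/C$ pairs $(I,\nu)$ with $|z-Q_{I}\xi-\nu|\leq C_{1}\rho$. There are at most $Cr^{-m-k\theta}$ pairs in total. Hence a $3C_{1}\rho$-separated set of such points $z$ has at most $Cr^{t-m-k\theta}$ elements. Since $r^{t-m-k\theta}\rho^{j}\to0$, \eqref{step1} follows. When $j=0$, this shows that the set is empty.

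{\bf Step 2.} For $x,x'\in B$ put $S(x,x')=(\Id-Q(x)^{t}Q(x'))|_{E}$. For $\zeta\in E$,
\[
S(x,x')\zeta=Q(x)^{t}(Q(x)-Q(x'))\zeta,\qquad\zeta\cdot S(x,x')\zeta=\tfrac12|(Q(x)-Q(x'))\zeta|^{2}.
\]
So $S(x,x')$ and $(Q(x)-Q(x'))|_{E}$ have the same kernel and the same rank.

For integers $q,c\geq0$ with $j=m-q\geq0$, let $W_{q,c}$ be the set of $z$ such that $B_{z}$ contains two compact sets $X,X'$ of positive $\Hd^{q}$ measure with $\rank S\geq c+1$ on $X\times X'$. We claim that, for almost every $\xi$,
\begin{align}\label{step2}
c+1>\frac k2+\frac{1-\theta}{\theta}\,j\quad\Longrightarrow\quad\Hd^{j}(W_{q,c})=0.
\end{align}
By compactness, it suffices to treat the subset $W^{\eta}$ for which $X,X'$ have $\Hd^{q}_{\infty}$ content at least $\eta$ and $s_{c+1}(S)\geq2\eta$ on $X\times X'$. Let $N_{r}(\xi)$ be the number of triples $(I,I',\nu)$, $\nu\in\mathcal{N}_{I'}$, such that
\begin{align}\label{triple}
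s_{c+1}(S(x_{I},x_{I'}))\geq\eta,\qquad|S(x_{I},x_{I'})\xi-Q_{I}^{t}\nu|\leq2C_{1}\rho.
\end{align}
By \eqref{slab}, $\int N_{r}(\xi)\,d\xi\leq Cr^{-2m-k\theta}\rho^{c+1}$.

Let $z\in W^{\eta}$, and let $I$ meet $X$ and $I'$ meet $X'$. By \eqref{net}, $|Q_{I}^{t}z-\xi|\leq C_{1}\rho$ and $|z-Q_{I'}\xi-\nu|\leq C_{1}\rho$ for some $\nu\in\mathcal{N}_{I'}$. If $r$ is small in terms of $\eta$, then $(I,I',\nu)$ satisfies \eqref{triple}. Thus $z$ accounts for at least $r^{-2q}/C$ triples, and points at distance at least $3C_{1}\rho$ account for different triples. It follows that
\[
\Hd^{j}(W^{\eta})\leq C\liminf_{r\to0}N_{r}(\xi)\,r^{2q}\rho^{j}.
\]
The integral of $N_{r}(\xi)r^{2q}\rho^{j}$ in $\xi$ is at most $Cr^{2\theta(c+1)-k\theta-2(1-\theta)j}$, which tends to $0$. Fatou's lemma gives \eqref{step2}. We fix $\xi$ for which \eqref{step2} holds for all $q$ and $c$.

{\bf Step 3.} Let $D_{q}=\{z:\dim\pi^{-1}(z)\geq q\}$. We claim that
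\begin{align}\label{step3}
D_{q}\subset W_{q,c}\cup Y_{t}\qquad\text{if }0\leq c<q\leq m\text{ and }t=q+\theta(q-c).
\end{align}
Let $z\in D_{q}$. Let $F$ be the set of points of $\pi^{-1}(z)$ all of whose closed neighborhoods in $\pi^{-1}(z)$ have dimension at least $q$. Then $F$ is closed, and $\dim F\geq q$ by (D1). Put $X=T^{-1}(F)$.

Suppose first that $\rank S(x,x')\geq c+1$ for some $x,x'\in X$. The rank is a lower semicontinuous function of $(T_{x},T_{x'})$. Applying \eqref{thick} to small closed neighborhoods of $T_{x}$ and $T_{x'}$ in $\pi^{-1}(z)$, we find that $z\in W_{q,c}$.

Otherwise, fix $x_{0}\in X$ and put $w(x)=u(x)-Q(x_{0})x$. The differential of $w$ along $E$ has rank at most $c$ on $X$. If $w(x)=w(x')$, then $x'\in L(x)$. So $T|_{X}$ factors through a continuous map of $w(X)$ onto $F$. The fibers of this map are convex, because $w$ is affine on each leaf. By Lemma \ref{lemconv} and (D2), $\Hd^{q}(w(X))>0$.

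By Taylor's formula, $w$ maps a subset of $X$ of diameter at most $s\leq1$ into the $Cs^{1+\theta}$-neighborhood of a disc of radius $Cs$ and dimension at most $c$. This neighborhood is covered by $Cs^{-c\theta}$ balls of radius $s^{1+\theta}$. Since $q(1+\theta)-c\theta=t$, we get $\Hd^{q}(w(X))\leq C\Hd^{t}(X)$. Hence $z\in Y_{t}$, and \eqref{step3} is proved.

{\bf Step 4.} Let $0\leq q\leq m$, $j=m-q$ and $p_{0}=k\theta/(2\theta-1)$. We show that $\Hd^{j}(D_{q})=0$.

If $j>p_{0}$, then $D_{q}\subset Y_{q}$ by \eqref{thick}, and \eqref{step1} applies with $t=q$.

If $j\leq p_{0}$, take $c=\lfloor k/2+(1-\theta)j/\theta\rfloor$. Then $\Hd^{j}(W_{q,c})=0$ by \eqref{step2}. The assumption on $m$ can be written as $\theta m>\frac32k\theta+2(1-\theta)p_{0}$. Since $\theta(q-c)\geq\theta m-j-k\theta/2$, it gives
\begin{align}\label{numer}
\theta(q-c)>k\theta-(2\theta-1)j\geq0.
\end{align}
So $q>c$, and $t=q+\theta(q-c)$ satisfies $m-t+k\theta<2\theta j$. By \eqref{step1} and \eqref{step3}, $\Hd^{j}(D_{q})=0$.

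Lemma \ref{lemHur} now gives $\dim\mathcal{K}\leq m-1$.
\end{proof}

\begin{remark}
The assumption on $m$ was used only to obtain \eqref{numer}. If $k=1$, $m=2$ and $\theta>2/3$, then $j\in\{0,1\}$ and $c=0$ in the second case of Step 4, and \eqref{numer} holds. So in this range Theorem \ref{Main02} holds with $\ell=1$. For $n=2$ this conclusion also follows from \cite{DP2020}.
\end{remark}

\subsection{The proofs of Theorem \ref{Main02} and Corollary \ref{Cor02}}

\begin{proof}[Proof of Theorem \ref{Main02}]
Assume that $x=0$ and $u(0)=0$, and suppose that $L(0)\cap E$ is compact. Choose a compact convex set $B\subset E\cap\Omega$ that contains $L(0)\cap E$ in its interior relative to $E$. Let $P_{E}$ be the orthogonal projection onto $E$, and put
\[
\sigma(y)=y-P_{E}Q(y)^{t}u(y)=-P_{E}Q(y)^{t}T_{y}(0),\qquad y\in B.
\]
This is a continuous function of $T_{y}$. By Proposition \ref{pro02} with $m=\ell+1$ and by (D3), $\sigma$ is a uniform limit of continuous maps $B\to E\setminus\{0\}$. On the relative boundary of $B$ we have $|u(y)|<|y|$, so
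\[
y\cdot\sigma(y)\geq|y|\,(|y|-|u(y)|)>0.
\]
By Brouwer's theorem, every continuous map close to $\sigma$ has a zero. This is a contradiction.

If a leaf $L(x)$ had dimension less than $n-\ell$, then some affine subspace of dimension $\ell+1$ would meet it only at $x$. We have just excluded this.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor02}]
(i) The condition on $\theta$ is equivalent to $n>\ell$. An immersion of a closed flat manifold lifts to a bounded isometric immersion $u$ of $\R^{n}$. Its leaves are closed and not compact, so they are unbounded. This is impossible, since $u$ preserves distances on each leaf.

(ii) We may assume that $n>\ell$. Write a leaf as $L=L_{0}+V$, where $V$ is a subspace and $L_{0}\subset V^{\perp}$ is closed, convex and contains no line. If $V\neq\R^{n}$, then $L_{0}$ has an exposed point $x$, so some hyperplane of $V^{\perp}$ meets $L$ only at $x$. Theorem \ref{Main02} gives $n-\dim V-1\leq\ell$.

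Let $x\in L$, let $\xi\in V$ be a unit vector, and put $\omega=Q(x)\xi$. For all $y\in\R^{n}$ and $t\in\R$,
\[
|u(y)-u(x)-t\omega|\leq|y-x-t\xi|.
\]
Letting $t\to\pm\infty$ gives $(u(y)-u(x))\cdot\omega=(y-x)\cdot\xi$. So $\partial_{\xi}u\cdot\omega=1$, and $\partial_{\xi}u=\omega$ everywhere.

(iii) We use Pogorelov's transformation \cite{P1973}. Write points of $\mathbb{H}^{n}$ as $(X_{0},X)\in\R\times\R^{n}$ with $X_{0}=\sqrt{1+|X|^{2}}$. Suppose that $f$ is a $C^{1,\theta}$ isometric immersion into $\R^{n+k}$ of a ball centered at $o=(1,0)$, with $f(o)=0$. Put
\[
Y_{0}=1+\tfrac12|f|^{2},\qquad Y=\big(f,\tfrac12|f|^{2}\big),\qquad\mu=X_{0}+Y_{0},\qquad x=\frac X\mu,\qquad y=\frac Y\mu.
\]
Since $Y_{0}^{2}-|Y|^{2}=1$, we have $|y|^{2}-|x|^{2}=(Y_{0}-X_{0})/\mu$. Expanding the squares, we find for two points $a,b$ at hyperbolic distance $s$ that
\begin{align}\label{pog}
\mu(a)\mu(b)\big(|y(a)-y(b)|^{2}-|x(a)-x(b)|^{2}\big)=|f(a)-f(b)|^{2}-4\sinh^{2}\frac s2.
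\end{align}
At $o$ we have $dx=dX/2$, so $x$ is a $C^{1,\theta}$ chart near $o$. The right-hand side of \eqref{pog} is $o(s^{2})$ as $b\to a$. Hence $y\circ x^{-1}$ is a $C^{1,\theta}$ isometric immersion of a Euclidean ball into $\R^{n+k+1}$. For $a\neq b$ the right-hand side is negative, because $|f(a)-f(b)|\leq s$. So all leaves of $y\circ x^{-1}$ are points. This contradicts Theorem \ref{Main02} in codimension $k+1$.
\end{proof}

\end{document}
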